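\documentclass[letterpaper]{article}
\usepackage[left=3cm,right=3cm,top=3.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,stmaryrd}

\def\GL{\mathrm{GL}}
\def\SO{\mathrm{SO}}
\def\Sp{\mathrm{Sp}}
\def\Mp{\widetilde{\Sp}}
\def\Gr{\mathrm{Gr}}
\def\IC{\mathrm{IC}}
\def\Sat{\mathrm{Sat}}
\def\Weil{\mathrm{Weil}}
\def\Rep{\mathrm{Rep}}
\def\Perf{\mathrm{Perf}}
\def\QCoh{\mathrm{QCoh}}
\def\Fr{\mathrm{Fr}}
\def\eu{\mathrm{eu}}
\def\cO{\mathcal{O}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cA{\mathcal{A}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fk{\mathfrak{k}}
\def\ft{\mathfrak{t}}
\def\fo{\mathfrak{o}}
\def\fp{\mathfrak{p}}
\def\bL{\mathbb{L}}
\def\bK{\mathbf{K}}
\def\shear{{\mathbin{\mkern-6mu\fatslash}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
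\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\pr}{pr}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title{The Derived Weil Representation for All Dual Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fu conjectured that the unramified derived Weil category of a general linear or even orthosymplectic dual pair is the category of equivariant perfect complexes on a sheared Slodowy slice, compatibly with both derived Hecke actions. We prove this conjecture in all ranks. We also prove its analogue for odd orthogonal and metaplectic groups, so that every irreducible dual pair is covered. The result holds for $\ell$-adic sheaves and for D-modules.
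\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Weil representations}\label{intro}
Let $F=k((t))$ and $\cO=k[[t]]$, and let $(G,H)$ be a dual pair acting on a symplectic space $V$. When $k$ is finite, the $G_\cO\times H_\cO$-fixed vectors of the Weil representation form a module over both spherical Hecke algebras, and this module encodes the unramified theta correspondence \cite{MVW}. A geometric theory was developed by Lafforgue and Lysenko \cite{LL,Ly}. Fu \cite{Fu} defined its derived version $\Weil_{G,H}$. This is a module over the derived Satake category $\Sat_G\otimes\Sat_H$, with a basic object $\delta$. We describe it in terms of the dual groups.

Over an algebraically closed field the irreducible dual pairs are the following, with orthogonal groups replaced by their identity components. The type refers to the dual groups.
\[
\begin{array}{c|c|cc|c|cc|c}
 &\text{type}&G&H&\text{range}&G^\vee&H^\vee&\kappa\\\hline
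1&\mathrm A&\GL_n&\GL_m&1\le n\le m&\GL_n&\GL_m&m-n\\
2&\mathrm O&\SO_{2n}&\Sp_{2m}&1\le n\le m&\SO_{2n}&\SO_{2m+1}&2m-2n+1\\
3&\mathrm O&\Sp_{2n}&\SO_{2m}&1\le n<m&\SO_{2n+1}&\SO_{2m}&2m-2n-1\\
4&\mathrm C&\SO_{2n+1}&\Mp_{2m}&0\le n\le m,\ m\ge1&\Sp_{2n}&\Sp_{2m}&2m-2n\\
5&\mathrm C&\Mp_{2n}&\SO_{2m+1}&1\le n<m&\Sp_{2n}&\Sp_{2m}&2m-2n
\end{array}
\]
Here $\Mp$ means the symplectic group with its metaplectic Satake category. Let $E$ and $E'$ be the standard representations of $G^\vee$ and $H^\vee$. Write $E'=E\oplus Z$, orthogonally in types O and C, so that $\dim Z=\kappa$.

If $\kappa\ge1$, take an $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\fh^\vee$ which acts trivially on $E$ and irreducibly on $Z$. Let $\gamma$ be the cocharacter given by $h$. Let $S=f+\mathfrak z_{\fh^\vee}(e)$ be the Slodowy slice, graded by $\tau\cdot s=\tau^2\gamma(\tau)s\gamma(\tau)^{-1}$. Denote by $x\in\fg^\vee$ the block $E\to E$ of $s\in S$.

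If $\kappa=0$, let $S$ be the space of triples $(x,u,u^*)\in\fg^\vee\oplus E\oplus E^*$, subject to $u^*=(u,\cdot)$ in type C. Give $x,u,u^*$ the degrees $2,1,1$. Put $s=x+uu^*\in\fh^\vee$ and $\gamma=1$.

In both cases let $X=H^\vee\times S$. The group $H^\vee$ acts by left translation, $G^\vee$ acts by right translation and on $S$, and $\tau\in\mathbb G_m$ acts by $(g,s)\mapsto(g\gamma(\tau)^{-1},\tau\cdot s)$. There is an equivariant map
\begin{equation}\label{moment}
X\longrightarrow\fg^\vee\times\fh^\vee,\qquad (g,s)\longmapsto(x,y),\quad y=gsg^{-1}.
\end{equation}
Regard $\cO(S)$ and $\cO(X)$ as associative dg algebras with zero differential. Then
\[
\QCoh_{\mathrm{perf}}^{G^\vee}(S^\shear):=\Perf^{G^\vee}(\cO(S))\simeq\Perf^{G^\vee\times H^\vee}(\cO(X))
\]
is a module over $\Sat_G\otimes\Sat_H$ through \eqref{moment} and the derived Satake equivalence.

\begin{thm}\label{main}
For every pair in the table, for $\ell$-adic sheaves over $\overline{\mathbb F}_p$ with $p$ odd and for D-modules over $\mathbb C$, there is an equivalence
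\[
\Weil_{G,H}\simeq\QCoh_{\mathrm{perf}}^{G^\vee}(S^\shear)
\]
of module $\infty$-categories over $\Sat_G\otimes\Sat_H$ which takes $\delta$ to the structure sheaf.
\end{thm}

\begin{remark}
The statement involves three normalizations. The spaces $\fg^{\vee*}$ and $\fh^{\vee*}$ are identified with $\fg^\vee$ and $\fh^\vee$ by Chern classes of opposite signs (Lemma \ref{chern}); this is the usual sign in the moment map of a right action. The Satake equivalences are lifted to $\infty$-categories by Frobenius weights (Section \ref{weights}). Finally, the isomorphism which commutes the two Hecke actions can be rescaled by a bicharacter without changing either action, and we fix it in Proposition \ref{comm}. In type O there is nothing to rescale.
\end{remark}

\begin{cor}\label{heart}
The simple objects of $\Weil_{G,H}^\heartsuit$ are the objects $W*\delta$ with $W\in\Irr G^\vee$, and these are pairwise non-isomorphic. If $\kappa\ge1$, then $W\mapsto W*\delta$ is an equivalence $\Rep(G^\vee)\simeq\Weil^\heartsuit_{G,H}$.
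\end{cor}

Rows 2 and 3, together with row 1 for $n<m$, are Conjecture 1 of \cite{Fu}. That paper treats row 1, and it obtains the Hecke compatibility under a monoidality hypothesis on Lysenko's functor. (The revised version of \cite{Ly} proves a tensor compatibility; we do not use it.) It attributes the case $n=m$ of row 1 to Chen and Wang. For D-modules, Mezer \cite{Me} proved row 2 for $n=m$ and announced that his approach extends to rows 2 and 3. Row 4 for $n=m$ is due to Braverman, Finkelberg, Kazhdan and Travkin \cite{BFKT}, and the ring object for $n=0$ was computed in \cite{BDFRT}. To our knowledge, the other cases of rows 2--5 have not been proved before.

As in these works, we classify orbits, compute a deequivariantized Ext algebra $A$, and use purity. The comparison in codimension one follows \cite{BFN,Fu}. The new step is the way in which $A$ is compared with $\cO(X)$. We do not start from a relation between the two Hecke actions. Each standard representation separately gives a class in $A$, and its degree forces the relation \eqref{rel}. The coordinates on $H^\vee$ are then recovered from a Cauchy matrix built out of these classes. This argument never takes the cohomology of a Satake sheaf, so it applies without change to metaplectic groups.

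\subsection{Relative Langlands duality}
The space $X$ is the Hamiltonian space of the Bessel period when $\kappa$ is odd, and of the Fourier--Jacobi period when $\kappa$ is even. Theorem \ref{main} is the equivalence of Hecke modules predicted by the local conjecture of \cite{BZSV} for $V$, with dual space $X$. The expected orthosymplectic duals are listed in \cite{FU}. For cases of the duality in the opposite direction, see \cite{BFGT,BFT}. We do not treat loop rotation or factorization.

\subsection{Connection with Coulomb branches}
The inner endomorphisms of $\delta$ form the ring object of \cite{BDFRT}. Its general properties are studied in \cite{Gi}, and the case of products of general linear groups in \cite{Di,DG}. Theorem \ref{main} identifies this ring object with $\cO(X)$. Hence the formula which \cite[\S1.3]{Fu} derives from the conjecture now holds in types A and O in every rank. Namely, the Coulomb branch of $(G\times H,V)$ is the preimage under \eqref{moment} of the product of the two Kostant slices.

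\section{Definition of the categories}
\subsection{Notations}
Until Section \ref{dmod} we take $k=\overline{\mathbb F}_p$ with $p$ odd, and coefficients $\Lambda=\overline{\mathbb Q}_\ell$. Let $\cL_\psi$ be an Artin--Schreier sheaf. Complexes are bounded and constructible. Weights refer to a sufficiently large finite field of definition.

Put $K=G\times H$, and let $V_1,V_2$ be the standard representations of the two factors. Then $V=V_1\otimes V_2$ in types O and C. In type A we take $V=T^*(V_1\otimes V_2)$, which differs from the convention of \cite{Fu} by the automorphism $g\mapsto{}^tg^{-1}$ of $G$.

Let $T\subset K$ be the diagonal torus. Its cocharacter lattice $X_\bullet=\mathbb Z^n\oplus\mathbb Z^m$ is the weight lattice of $K^\vee=G^\vee\times H^\vee$. We give it the standard inner product. Put
\[
\ft=X_\bullet\otimes\Lambda,\qquad R=H^\bullet_K(\mathrm{pt})\subset\Lambda[\ft],\qquad \fo=\Lambda[\ft][\text{roots}^{-1}],\qquad \bL=\mathrm{Frac}\,\fo.
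\]
For $\mu=(\mu_G,\mu_H)\in X_\bullet$, define linear forms on $\ft$ by $x_\mu=-(\mu_G,\cdot)$ and $y_\mu=(\mu_H,\cdot)$. We identify $\ft$ with $\ft^\vee$ so that the weight $\mu$ becomes $x_\mu+y_\mu$. The root hyperplanes of $K$ and $K^\vee$ then agree.

The letters $\alpha$ and $\beta$ always denote weights of $E$ and $E'$ respectively. A zero weight occurs only in type O, for exactly one of the two spaces. Two facts can be read off the table.
\begin{itemize}
\item Each $y_\beta-x_\alpha$ is nonzero and not proportional to a root.
\item Apart from multiples of roots in type C, the weights of $V$ are the forms $\pm(y_\beta-x_\alpha)=\pm(\alpha+\beta,\cdot)$ with $\alpha,\beta\ne0$. Each has multiplicity one.
\end{itemize}

\subsection{Lattice model}
Let $\omega_F$ be the $F$-valued symplectic form on $V_F$, and let $\omega$ be its residue. The space $V^{(r)}=t^{-r}V_\cO/t^rV_\cO$ contains the Lagrangian $L=V_\cO/t^rV_\cO$. Let $\Weil^{(r)}$ be the category of $K_\cO$-equivariant complexes on $V^{(r)}$ which are equivariant under the translations $w\mapsto w+l$, $l\in L$, against $\cL_\psi(\frac12\omega(w,l))$. Following \cite[\S2.3]{Fu}, $\Weil_{G,H}$ is the increasing union of these categories.

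Restriction to a Lagrangian complement $V^-$ of $L$ identifies $(L,\psi)$-equivariant complexes with complexes on $V^-\cong t^{-r}V_\cO/V_\cO$. Supports and the perverse t-structure are taken there. The object $\delta$ is the skyscraper at $0$, so $\Ext^\bullet(\delta,\delta)=R$.

\subsection{Hecke action}
The metaplectic extension of $\Sp(V)_F$ is the gerbe of square roots of $\det(V_\cO:gV_\cO)$. It splits over each group in the table other than $\Mp$, and we fix such splittings. For $\Mp$ the Satake category consists of genuine sheaves on the gerbe.

The action of $\Sat_K=\Sat_G\otimes\Sat_H$ is that of \cite[Theorem 1, \S4.1]{Fu}. It is given by the kernels of the canonical intertwining operators \cite[Theorem 1]{LL}. These kernels are genuine, so the same formula defines the action for $\Mp$. They and their composites are shifted perverse sheaves. Their spaces of isomorphisms are therefore discrete, and no higher associativity data have to be chosen. The action commutes with Frobenius.

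We only need the formula for the action on $\delta$. If $\cK$ is supported on a projective variety $Y\subset\Gr_K$ and $r$ is large, then
\begin{equation}\label{act}
\cK*\delta=\pr_!(\cK\otimes\Theta),\qquad \pr\colon Y\times V^{(r)}\to V^{(r)},
\end{equation}
where $\Theta$ is the kernel for the pair of Lagrangians $V_\cO$ and $gV_\cO$. The formula also makes sense when $\cK$ is only $T$-equivariant. On the open set where $gV_\cO$ is transversal to a given $V^-$, it is the graph of a quadratic form $q_g$ on $L$. There $\Theta|_{V^-}$ is the normalized Fourier transform of $\cL_\psi(q_g)$ along $L$ \cite[\S\S2.3, 3.3]{LL}. This has two consequences.
\begin{itemize}
\item[(H1)] The fibre $\Theta_g$ is pure of weight zero. It is a rank one local system on $gV_\cO+V_\cO$, trivial along $gV_\cO$. On $V^-$ it lies in degree $-d(g)$, where $d(g)=\dim(gV_\cO+V_\cO)/V_\cO$.
\item[(H2)] If $\cK$ is perverse and pure, so is $\cK\otimes\Theta$. By the decomposition and hard Lefschetz theorems \cite{BBD}, $\cK*\delta$ is a sum of shifted simple objects, and its perverse cohomology is symmetric about degree $0$.
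\end{itemize}
The decomposition in (H2) is equivariant, because the Lefschetz class is equivariant and $K_\cO$ is connected.

\subsection{Derived Satake equivalence}
Put $B=\Sym(\fk^\vee[-2])$. There is a monoidal equivalence $\Sat_K\simeq\Perf^{K^\vee}(B)$ which takes the intersection complex of $\overline{\Gr^\lambda}$ to $W_\lambda\otimes B$, where $W_\lambda$ is irreducible of highest weight $\lambda$. This is \cite[Theorem 5]{BF}, combined for $\Mp$ with the metaplectic derived Satake equivalence of \cite{DLYZ}. We take the product of the equivalences for $G$ and $H$. Before Section \ref{formality} we use it only for perverse sheaves and the Ext groups between them. Write $\IC_W$ for the sheaf corresponding to $W\otimes B$, and $W*\delta$ for $\IC_W*\delta$. The sheaves $\IC_W$ are pointwise pure \cite{KL,Lu}.

Let $x$ and $y$ be the equivariant first Chern classes of the determinant line bundles on $\Gr_G$ and $\Gr_H$. We scale them so that their restrictions to the $T$-fixed point $t^\mu$ are $x_\mu$ and $y_\mu$.

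\section{Irreducible objects}\label{irred}
In this section we bound the number of simple objects. The orbit analysis is a form of the classical lattice model argument \cite[Ch.~5]{MVW}; compare \cite[\S3]{Fu} and \cite{BFT,Me}.

\subsection{Relevant orbits}
For $w\in V_F$, let $\Gamma_w\subset K_\cO$ be the stabilizer of $w+V_\cO$. The map $g\mapsto\frac12\omega(w,gw)$ is an additive character of $\Gamma_w$. Call $w$ \emph{relevant} if the pullback of $\cL_\psi$ to the identity component of $\Gamma_w$ is trivial. Objects of $\Weil_{G,H}$ have zero stalks at all other points.

In the next two propositions $V_1$ is any orthogonal space, $V_2$ is any symplectic space, and $K=\SO(V_1)\times\Sp(V_2)$.

\begin{prop}\label{orbits}
Every relevant orbit in $V_F/V_\cO$ contains an element
\[
w=\sum_{i=1}^j t^{-\lambda_i}\xi_i\otimes\eta_i,\qquad\lambda_1\ge\dots\ge\lambda_j\ge1,
\]
where $(\xi_i)$ and $(\eta_i)$ are bases of isotropic subspaces of $V_1$ and $V_2$.
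\end{prop}

\begin{proof}
We use induction on the order $a$ of the pole of $w$. Suppose $a\ge1$ and put $\tilde w=t^aw$. The congruence subgroup of level $t^a$ lies in $\Gamma_w$. On it the character factors through $t^a\fk_\cO/t^{2a}\fk_\cO$, where it is the linear form $D\mapsto\frac12\omega(w,Dw)$. So relevance gives
\begin{equation}\label{mom}
\omega_F(D\tilde w,\tilde w)\in t^a\cO\qquad\text{for all }D\in\fk.
\end{equation}
In particular the moment map vanishes at $w_0=\tilde w\bmod t$. This means that $w_0=\sum_{i\le b}\xi_i\otimes\eta_i$ for bases of isotropic subspaces $I_1\subset V_1$ and $I_2\subset V_2$.

Choose Witt decompositions $V_i=I_i\oplus V_i'\oplus I_i^*$ and put $V'=V_1'\otimes V_2'$. Let $\fk''\subset\fk$ consist of the elements whose blocks $V_i'\to V_i'$ vanish. The space $U=\fk w_0=\fk''w_0$ is isotropic and orthogonal to $V'$. Its dimension is $2b^2+b\dim V_1'+b\dim V_2'$, so it is Lagrangian in $V'^\perp$. Choose a complement $U^-$ of $U$ in $V'^\perp$.

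Acting successively by elements congruent to $1+t^iD$ modulo $t^{i+1}$, we may assume that
\[
\tilde w=w_0+w'+w'',\qquad w'\in tV'_\cO,\quad w''\in tU^-_\cO.
\]
For $D\in\fk''$ we have $DV'\subset V'^\perp$, and hence
\[
\omega_F(D\tilde w,\tilde w)=\omega_F\big(D(2w_0+2w'+w''),\,w''\big).
\]
The spaces $U$ and $U^-$ are paired perfectly. Looking at the leading coefficient of $w''$, we see that \eqref{mom} forces $w''\equiv0\bmod t^a$. Thus $w\equiv t^{-a}w_0+t^{-a}w'$ modulo $V_\cO$.

The group $\SO(V_1')\times\Sp(V_2')$ fixes $w_0$, so $t^{-a}w'$ is relevant for this group. It has a pole of smaller order, and the induction hypothesis applies.
\end{proof}

\subsection{Stabilizers}
\begin{prop}\label{stab}
For $w$ as in Proposition \ref{orbits}, the group $\Gamma_w$ is connected.
\end{prop}

\begin{proof}
View $w$ as a map $V_{2,F}\to V_{1,F}$, and write $*$ for adjoints. Let $\mathcal E$ be the algebra of pairs $(g_1,g_2)\in\End(V_{1,\cO})\times\End(V_{2,\cO})$ such that $g_1w-wg_2$ and $g_1^*w-wg_2^*$ are integral. It is stable under $*$. Its unitary group is the stabilizer of $w+V_\cO$ in $\mathrm O(V_1)_\cO\times\Sp(V_2)_\cO$.

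For $a\ge1$, let $I_{1,a}$ and $I_{2,a}$ be spanned by the $\xi_i$ and the $\eta_i$ with $\lambda_i=a$. Choose Witt decompositions $V_i=V_i'\oplus\bigoplus_a(I_{i,a}\oplus I_{i,a}^*)$. The map $g_1$ preserves the lattice $M=wV_{2,\cO}+V_{1,\cO}$. So $g_1\bmod t$ preserves $\bigoplus_{a'\ge a}I_{1,a'}$, which is the reduction of $t^aM\cap V_{1,\cO}$. The same holds for $g_1^*$, so $g_1\bmod t$ also preserves the orthogonal complements of these spaces. The corresponding statements hold for $g_2$.

The coefficient of $t^{-a}$ in the block $I_{2,a}^*\to I_{1,a}$ of $g_1w-wg_2$ must vanish. Hence the diagonal blocks of $g_1$ on $I_{1,a}$ and of $g_2$ on $I_{2,a}^*$ agree modulo $t$, and similarly for the adjoints. Taking diagonal blocks modulo $t$ therefore gives a homomorphism
\[
\mathcal E\longrightarrow\End V_1'\times\End V_2'\times\prod_a\big(\End I_{1,a}\times\End I_{1,a}^*\big)
\]
with pronilpotent kernel $\mathcal J$. Constant matrices split it, compatibly with $*$.

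The Cayley transform identifies the unitary elements of $1+\mathcal J$ with the vector space of skew elements of $\mathcal J$. So $\Gamma_w$ is an extension of $\SO(V_1')\times\Sp(V_2')\times\prod_a\GL(I_{1,a})$ by a connected group.
\end{proof}

\begin{cor}\label{count}
For every pair in the table, the number of simple perverse sheaves in $\Weil^{(r)}$ is at most the number of dominant weights $\lambda$ of $G^\vee$ with all $|\lambda_i|\le r$.
\end{cor}

\begin{proof}
Consider types O and C. By Witt's theorem, each partition with at most $n$ parts, all at most $r$, accounts for at most one orbit in Proposition \ref{orbits}. The only exception is when $G=\SO_{2n}$ and there are $n$ parts, in which case it accounts for at most two. This is the stated number. By Proposition \ref{stab}, each relevant orbit gives at most one simple object.

In type A, the Fourier transform identifies $\Weil^{(r)}$ with the equivariant category of the space of $n\times m$ matrices over $t^{-r}\cO/t^r\cO$ \cite[\S2.4]{Fu}. The orbits are classified by elementary divisors $r\ge\lambda_1\ge\dots\ge\lambda_n\ge-r$. The stabilizers are unit groups of algebras, so they are connected.
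\end{proof}

\section{Deequivariantization}
\subsection{The Ext algebra}
Put $A=\bigoplus_{W\in\Irr K^\vee}\Ext^\bullet(\delta,W*\delta)\otimes W^*$. This is a graded associative algebra with an action of $K^\vee$, and
\begin{equation}\label{ext}
\Ext^\bullet(W*\delta,W'*\delta)=(\Hom(W,W')\otimes A)^{K^\vee}
\end{equation}
compatibly with composition. Acting on $\delta$ gives an equivariant homomorphism $B\to A$. Its image is central, because the action is a bifunctor and the Satake equivalence is monoidal. We have $B^{K^\vee}=A^{K^\vee}=R$. Under \eqref{ext}, the action of the sheaves $\IC_W$ on the objects $W'*\delta$ becomes the tensor product over $B$ of the free modules $W\otimes B$ and $W'\otimes A$.

\begin{prop}\label{pure}
Let $W=W_\lambda$. Each $\Ext^i(W*\delta,\delta)$ is finite-dimensional and pure of weight $i$, and $\Ext^\bullet(W*\delta,\delta)$ is a free $R$-module. Restriction to the open orbit is a surjection
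\[
\Ext^{i+d(t^\lambda)-\dim\Gr^\lambda}(W*\delta,\delta)\longrightarrow H^i_{K_\cO}(\Gr^\lambda).
\]
In particular $A$ is free over $R$.
\end{prop}

\begin{proof}
Let $\theta$ be the restriction of $\Theta$ to $Y\times\{0\}$. By \eqref{act} and base change, $\Ext^\bullet(W*\delta,\delta)$ is the equivariant cohomology of the dual of $R\Gamma_c(Y,\IC_W\otimes\theta)$.

Filter this complex by the orbits $\Gr^\mu$, and on each orbit by cohomology sheaves. These sheaves are constant, because the stabilizers are connected. The $j$-th one is pure of weight $j$, by (H1) and the pointwise purity of $\IC_W$. Each step thus contributes shifted and twisted copies of $H^\bullet_{K_\cO}(\Gr^\mu)$, pure of weight $i$ in total degree $i$. So all connecting maps vanish. Each $H^\bullet_{K_\cO}(\Gr^\mu)$ is free over $R$. Finally, on the open orbit $\IC_W\otimes\theta=\Lambda[\dim\Gr^\lambda+d(t^\lambda)]$, which gives the stated shift.
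\end{proof}

\subsection{Restriction to the torus}
For all the Ext groups above, passing from $K_\cO$ to $T$ amounts to applying $\otimes_R\Lambda[\ft]$. The $T$-equivariant cohomology of $Y\setminus Y^T$ is killed by a product of roots. Therefore
\begin{equation}\label{fixed}
\IC_W\longrightarrow\bigoplus_\mu i_{\mu*}i_\mu^*\IC_W,\qquad i_\mu\colon\{t^\mu\}\hookrightarrow\Gr_K,
\end{equation}
becomes an isomorphism once the $T$-equivariant Ext groups are tensored with $\fo$. The classes $x,y$ act on the $\mu$-th summand by $x_\mu,y_\mu$. If $\mu$ is an extremal weight of an irreducible $W$, then $i_\mu^*\IC_W$ is one-dimensional.

The determinant line bundles are multiplicative, so $x$ and $y$ are derivations of the monoidal functor $W\mapsto\IC_W$. By Tannakian formalism they are equivariant linear maps $x\colon\fg^{\vee*}\to\fg^\vee$ and $y\colon\fh^{\vee*}\to\fh^\vee$. For untwisted groups the next lemma is known from \cite{BF}; see also \cite{Me}.

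\begin{lem}\label{chern}
The pair $(x,y)$ is an isomorphism $\Spec B\simeq\fk^\vee$. Under it, the composite $\ft=\ft^\vee\subset\fk^\vee\to\Spec R$ is the natural projection.
\end{lem}

\begin{proof}
By \eqref{fixed}, $x_\mu$ is an eigenvalue of $x$ on an irreducible $W$ for each extremal weight $\mu$ of $W$. So the characteristic polynomial of $x$ on $E$ is $\prod_\alpha(z-x_\alpha)$; an eigenvalue $0$ is automatic for an odd orthogonal group. The image of the map $x$ is thus an ideal of $\fg^\vee$ of full rank, so $x$ is an isomorphism. The characteristic polynomial determines all invariants except for the sign of the Pfaffian of $\SO_{2n}$. That sign is fixed by the eigenvalue on $W_{(1,\dots,1)}$. The same argument applies to $y$.
\end{proof}

From now on $x$ and $y$ are the tautological matrices on $\fk^\vee$. Their characteristic polynomials on $E$ and $E'$ are $\chi_x(z)=\prod_\alpha(z-x_\alpha)$ and $\chi_y(z)=\prod_\beta(z-y_\beta)$.

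For an equivariant $B$-module $P$, put $\bar P=P\otimes_B\fo$, and let $\bar P_\mu$ be its part of $T^\vee$-weight $-\mu$. We have $\Spec(B\otimes_R\fo)=K^\vee/T^\vee\times\Spec\fo$. Hence $P\otimes_R\fo\mapsto\bar P$ is a tensor equivalence from equivariant $B\otimes_R\fo$-modules to $X_\bullet$-graded $\fo$-modules, and
\begin{equation}\label{ind}
(W\otimes P)^{K^\vee}\otimes_R\fo=\bigoplus_\mu W(\mu)\otimes\bar P_\mu,
\end{equation}
where $W(\mu)$ is the weight space. Put
\[
\eu_\mu=\prod_{\{\pm\pi\}}\pi^{|\pi(\mu)|},
\]
the product being over pairs of opposite weights of $V$.

\begin{prop}\label{abel}
For every $\mu\in X_\bullet$, the $\fo$-module $\bar A_\mu$ is free of rank one, and $\bar A_{-\mu}\bar A_\mu=\eu_\mu\fo$.
\end{prop}

\begin{proof}
Take $W$ irreducible with extremal weight $\mu$. The modules $\Ext^\bullet(\delta,W*\delta)\otimes_R\fo$ and $\Ext^\bullet(W*\delta,\delta)\otimes_R\fo$ are decomposed both by \eqref{ind} and by \eqref{fixed}. The modules are torsion-free, and each decomposition is the eigenspace decomposition for $x+y$. So the two agree. The product $\bar A_{-\mu}\otimes\bar A_\mu\to\fo$ is therefore obtained by extension of scalars from the composition
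\[
\Ext_T^\bullet(\Theta_{t^\mu},\delta)\otimes\Ext^\bullet_T(\delta,\Theta_{t^\mu})\longrightarrow\Lambda[\ft].
\]
Use the $T$-stable complement $V^-=t^{-1}V[t^{-1}]$. By (H1), $\Theta_{t^\mu}$ is a shifted constant sheaf on the vector space $V^-\cap t^\mu V_\cO$. Both Ext modules are then free of rank one. Their generators compose to the Euler class of this vector space, which is $\pm\eu_\mu$.
\end{proof}

Consequently $\bar A\otimes_\fo\bL$ is a twisted group algebra of $X_\bullet$. Its nonzero homogeneous elements are invertible, and elements of opposite weights commute.

\section{The action by standard representations}
\subsection{Generators and relations}
Choose weight bases of $E$ and $E'$, with the vector of weight zero, if any, of norm one. By \eqref{ind}, an element $u\in(E\otimes A)^{K^\vee}$ has components $u_\alpha\in\bar A_\alpha$, and $u^*\in(E^*\otimes A)^{K^\vee}$ has components $u^*_\alpha\in\bar A_{-\alpha}$. We use the same notation for $E'$.

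\begin{prop}\label{gens}
There are invariants $u\in E\otimes A$ and $u^*\in E^*\otimes A$ of degree $1+\kappa$, and invariants $v\in E'\otimes A$ and $v^*\in E'^*\otimes A$ of degree $1-\kappa$, such that
\begin{equation}\label{rel}
u_\alpha^*u_\alpha=-\frac{\chi_y(x_\alpha)}{\chi_x'(x_\alpha)},\qquad
v_\beta^*v_\beta=\frac{\chi_x(y_\beta)}{\chi_y'(y_\beta)}
\end{equation}
for all $\alpha$ and $\beta$. In types O and C they can be chosen so that
\begin{equation}\label{selfdual}
u^*=-(\cdot,u),\qquad v^*=(v,\cdot).
\end{equation}
\end{prop}

\begin{proof}
We construct $u$ and $u^*$. The argument does not use $\kappa\ge0$, so it also gives $v$ and $v^*$.

Let $\alpha\ne0$. Then $d(t^\alpha)=\dim V_2$. The orbit of $t^\alpha$ has dimension $\dim V_1-1$, $\dim V_1-2$ or $\dim V_1$, according as $G$ is linear, orthogonal or symplectic. In every row the difference of these two numbers is $1+\kappa$.

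Lift the class $1$ along the surjection of Proposition \ref{pure}, for $W=E$. For $\SO_2$, do this for both summands of $E$. We obtain $u^*$ of degree $1+\kappa$. The surjection commutes with $x$, and $1$ is nonzero at every fixed point of the open orbit. Hence $u_\alpha^*\ne0$ for all $\alpha\ne0$. In type A, construct $u$ in the same way from $E^*$. In the other types, define it by \eqref{selfdual}.

Let $\adj$ denote the adjugate matrix, and put $P(z)=u^*\adj(z-x)u\in R[z]$. For $\alpha\ne0$,
\[
P(x_\alpha)=\chi_x'(x_\alpha)\,u_\alpha^*u_\alpha
\]
is a nonzero homogeneous polynomial on $\ft$ of degree $(1+\kappa)+(\dim E-1)=\dim E'$. By Proposition \ref{abel} it is divisible by $y_\beta-x_\alpha$ for every $\beta\ne0$. If $E'$ has the weight $0$, then $E$ is even orthogonal. In that case $x_\alpha$ is not a root and divides $\chi'_x(x_\alpha)$, so it divides $P(x_\alpha)$ as well. Comparing degrees gives $P(x_\alpha)=c_\alpha\chi_y(x_\alpha)$ with $c_\alpha\in\Lambda^\times$.

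The constant $c_\alpha$ is independent of $\alpha$, by symmetry under the Weyl group. For $\SO_2$, use instead that $u^*_\alpha u_\alpha=u^*_{-\alpha}u_{-\alpha}$ and that $\chi_y$ is odd. After rescaling, \eqref{rel} holds for all $\alpha\ne0$.

It remains to treat $\alpha=0$, where $\dim E=2n+1$ and $E'$ is even orthogonal. Put $\Delta=\chi_x'(0)$. This is one of the polynomial generators of $R$, hence a prime. Let $\wp\in(E\otimes B)^{K^\vee}$ be the multiple of $x^{\wedge n}\in\wedge^{2n}E\cong E$ with $(\wp,\wp)=\Delta$. Its only nonzero component is $\wp_0$.

Both $\sum_\alpha u_\alpha^*u_\alpha$ and $\sum_\alpha\chi_y(x_\alpha)/\chi'_x(x_\alpha)$ lie in $R$. In their sum the terms with $\alpha\ne0$ cancel, leaving $-u_0^2+\Pf(y)^2/\Delta\in R$. Since $(u,\wp)=u_0\wp_0\in R$, we get
\[
(u,\wp)^2\equiv\Pf(y)^2\pmod\Delta.
\]
Thus $(u,\wp)=\pm\Pf(y)+b\Delta$ for a homogeneous $b\in R$. Replace $u$ by $u-b\wp$. This does not change $u_\alpha$ for $\alpha\ne0$, and it gives
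\begin{equation}\label{pf}
u_0=\pm\Pf(y)/\wp_0.
\end{equation}
Now \eqref{rel} also holds for $\alpha=0$.
\end{proof}

Note that for $\alpha,\beta\ne0$ the right-hand sides of \eqref{rel} generate the ideals $\eu_\alpha\fo$ and $\eu_\beta\fo$.

\subsection{Compatibility of two actions}
The monoidal categories $\Sat_G$ and $\Sat_H$ are graded by the character groups $\Xi_G$ and $\Xi_H$ of the centres of $G^\vee$ and $H^\vee$. A bicharacter $\Xi_G\times\Xi_H\to\Lambda^\times$ defines a $2$-cocycle on $\Xi_G\times\Xi_H$, by which we may twist the action of $\Sat_K$. This rescales the isomorphism commuting the two actions and changes neither of them. It twists the product of $A$ by the same cocycle, and Propositions \ref{pure}--\ref{gens} remain valid. In type O one of the two groups is trivial.

\begin{prop}\label{comm}
There is a unique bicharacter for which the twisted algebra $A$ is commutative.
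\end{prop}

\begin{proof}
For nonzero $r_\mu\in\bar A_\mu$ and $r_\nu\in\bar A_\nu$, write $r_\mu r_\nu=c(\mu,\nu)r_\nu r_\mu$. Then $c$ is an alternating bicharacter of $X_\bullet$ with values in $\bL^\times$.

Let $\pi$ be a prime element of $\fo$. The $\mu$ for which $\eu_\mu$ is a unit at $\pi$ form a sublattice of corank at most one. For such $\mu$, a generator of $\bar A_\mu$ is invertible after localizing at $\pi$. Conjugation by it is an automorphism of each localized $\bar A_\nu$, so $c(\mu,\nu)$ is a unit at $\pi$. The alternating form $\mathrm{val}_\pi\,c$ thus has a radical of corank at most one, and so it vanishes. Hence $c$ takes values in $\fo^\times$.

To treat the root hyperplanes, write the matrices in any basis and consider the invariant
\[
P(z,z')=\sum_{i,j,i',j'}\adj(z-x)_{ij}\,\adj(z'-x)_{i'j'}\;u_i^*u^*_{i'}u_ju_{j'}\ \in R[z,z'].
\]
Evaluating in $\bar A$ and using \eqref{rel}, we find
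\[
c(\alpha,\alpha')=\frac{P(x_\alpha,x_{\alpha'})}{\chi_y(x_\alpha)\chi_y(x_{\alpha'})}.
\]
Replacing $(u,u^*,x)$ by $(v,v^*,y)$ in one or both places gives similar formulas for the other pairs of weights of $E\oplus E'$. No denominator is divisible by a root. These weights generate $X_\bullet$, and $c(\mu,\nu)^{-1}=c(\nu,\mu)$. So $c$ takes values in $\Lambda[\ft]^\times=\Lambda^\times$.

Every root of $G^\vee$ has the form $\alpha-\alpha'$. For a weight $\nu$ of $E\oplus E'$, the formulas show that the constants $c(\alpha,\nu)$ and $c(\alpha',\nu)$ agree on the hyperplane $x_\alpha=x_{\alpha'}$. So they are equal. The same holds for the roots of $H^\vee$, and $c$ descends to $\Xi_G\times\Xi_H$.

Both factors are cyclic, so $c$ is determined by its pairing between them. Exactly one twist makes it trivial. The algebra $\bar A$ is then commutative, and so is $A\subset A\otimes_R\fo$.
\end{proof}

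We use this normalization from now on.

\section{Localization}
In this section we prove the following.

\begin{thm}\label{alg}
There is an isomorphism $A\simeq\cO(X)$ of graded $K^\vee$-equivariant $B$-algebras.
\end{thm}

\subsection{Linear algebra}
Put $A'=\cO(X)$. Suppose first that $\kappa\ge1$. Let $\zeta\in Z$ and $\zeta^*\in Z^*$ be the vectors killed by $e$, normalized by $\zeta^*f^{\kappa-1}\zeta=1$. In types O and C we scale them so that $\zeta^*=(\zeta,\cdot)$. The elements of $S$ are the matrices
\[
s=\begin{pmatrix}x&u\zeta^*\\\zeta u^*&s_0\end{pmatrix},\qquad x\in\fg^\vee,\ u\in E,\ u^*\in E^*.
\]
Here $s_0$ lies in the Kostant slice of $\mathfrak{gl}(Z)$, $\mathfrak{so}(Z)$ or $\mathfrak{sp}(Z)$, and $u^*=-(\cdot,u)$ in types O and C. On $X$ define
\[
v=g\zeta,\qquad v^*=\zeta^*g^{-1},\qquad\phi=g|_E,\qquad\phi^*=\pr_E\circ g^{-1}.
\]
If $\kappa=0$, use the same formulas with $u,u^*$ in place of $\zeta,\zeta^*$, and put $\chi_{s_0}=1$. In all cases these are covariants. The degrees of $u,u^*,v,v^*$ are as in Proposition \ref{gens}, and \eqref{selfdual} holds. Moreover
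\begin{equation}\label{cauchy}
y\phi-\phi x=vu^*,\qquad\phi^*y-x\phi^*=uv^*.
\end{equation}

\begin{lem}\label{model}
The algebra $A'$ is torsion-free over $R$, and it is generated over $B$ by the entries of $u,u^*,v,v^*,\phi,\phi^*$. The relations \eqref{rel} hold in $\bar A'$. In type O, so does \eqref{pf} or its analogue for $v_0$.
\end{lem}

\begin{proof}
For $\kappa\ge1$, the number $\zeta^*s_0^i\zeta$ is $0$ for $i<\kappa-1$ and $1$ for $i=\kappa-1$. Hence $\zeta^*(z-s_0)^{-1}\zeta=1/\chi_{s_0}(z)$. Taking Schur complements gives
\begin{equation}\label{schur}
\frac{\chi_y(z)}{\chi_x(z)}=\chi_{s_0}(z)-u^*(z-x)^{-1}u,\qquad
\frac{\chi_x(z)}{\chi_y(z)}=v^*(z-y)^{-1}v.
\end{equation}
For $\kappa=0$ the same formulas hold, with $1$ added to the right side of the second. Taking residues gives \eqref{rel}.

Fix a diagonal $x$ with distinct eigenvalues. By the first formula, we can choose $s_0,u,u^*$ so that $\chi_y$ is the characteristic polynomial of any given element of $\fh^\vee$. So $X\to\Spec R$ is dominant, and the domain $A'$ is torsion-free over $R$. If $\dim E$ is odd in type O, then \eqref{rel} gives $(u,\wp)^2=\Pf(y)^2$ in $A'$. Hence $(u,\wp)=\pm\Pf(y)$, which is \eqref{pf}. The case of $E'$ is the same.

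Generation is clear for $\kappa=0$, so let $\kappa\ge1$. The entries of $s_0$ are polynomials in the coefficients of $\chi_{s_0}$, and these lie in $R$ by \eqref{schur}. For $i<\kappa$ we have $y^iv=gs_0^i\zeta$. The vectors $s_0^i\zeta$ are obtained from the basis $f^i\zeta$ of $Z$ by a unitriangular matrix over $R$. So $g$ is a polynomial in the proposed generators. The same argument with $v^*$ and $\phi^*$ gives $g^{-1}$, and $s=g^{-1}yg$.
\end{proof}

\subsection{The generic point}
In type O, change the sign of $u$ or $v$ in $A$ if necessary, so that the signs in \eqref{pf} are the same for $A$ and $A'$.

Consider the commutative $\bL$-algebra with generators $u_\alpha,u_\alpha^*,v_\beta,v_\beta^*$ and relations \eqref{rel}, together with \eqref{selfdual} and \eqref{pf} where they apply. It is a Laurent polynomial ring with one-dimensional weight spaces, so its only proper graded ideal is zero. It maps onto $\bar A\otimes\bL$ by Proposition \ref{abel}. It also maps onto $\bar A'\otimes\bL$, because \eqref{cauchy} reads
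\begin{equation}\label{entries}
\phi_{\beta\alpha}=\frac{v_\beta u_\alpha^*}{y_\beta-x_\alpha},\qquad
\phi^*_{\alpha\beta}=\frac{u_\alpha v_\beta^*}{y_\beta-x_\alpha}.
\end{equation}
Both targets are nonzero, so both maps are isomorphisms.

Now take the polynomial algebra over $B$ on the entries of $u,u^*,v,v^*$. Its maps to $A$ and $A'$ become surjective, with the same kernel, after applying $\otimes_R\bL$. Since $A$ and $A'$ are torsion-free over $R$, the kernels were already equal. Let $C$ be the common image. We obtain equivariant inclusions
\[
C\subset A\subset C\otimes_R\mathrm{Frac}\,R,\qquad C\subset A'\subset C\otimes_R\mathrm{Frac}\,R.
\]
The gradings of $A$ and $A'$ both extend that of $C$. So it suffices to show that $A=A'$.

\subsection{Codimension one}
\begin{prop}\label{codim}
For every prime $\fp\subset R$ of height one, $A_\fp=A'_\fp$.
\end{prop}

\begin{proof}
Let $\rho=\prod_{\alpha,\beta}(y_\beta-x_\alpha)\in R$ be the resultant.

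\emph{Suppose $\rho\notin\fp$.} The linear operators on the left of \eqref{cauchy} have determinant $\pm\rho$, so $A'_\fp=C_\fp$. By \eqref{rel}, the matrix $(u^*x^{i+j}u)_{0\le i,j<\dim E}$ also has determinant $\pm\rho$. Hence the vectors $x^iu$ form an invariant basis of $E\otimes C_\fp$. In the same way $E^*$, $E'$ and $E'^*$ become trivial over $C_\fp$. Every irreducible representation of $K^\vee$ occurs in a tensor product of these. So an equivariant $C_\fp$-module without invariants is zero. This applies to $A_\fp/C_\fp$, because $A^{K^\vee}=R$.

Otherwise $\fp$ lies under some $\pi=y_\beta-x_\alpha$. The local ring $\fo_\pi$ is faithfully flat over $R_\fp$, so it suffices to compare the localizations $\bar A_\pi$ and $\bar A'_\pi$. By Lemma \ref{model}, $\bar A'_\pi$ is generated over $\bar C_\pi$ by those fractions \eqref{entries} whose denominator is $\pm\pi$.

\emph{Suppose $\alpha=0$;} the case $\beta=0$ is the same. All $\eu_\mu$ are units at $\pi$. So the components of $u$ and $v$ of nonzero weight are units of $\bar C_\pi$, and $\bar A_\pi=\bar C_\pi$. By \eqref{pf}, $\pi$ divides $u_0=-u_0^*$. Hence also $\bar A'_\pi=\bar C_\pi$.

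\emph{Suppose $\alpha,\beta\ne0$.} Then $u_\alpha^*u_\alpha$ and $v_\beta^*v_\beta$ are uniformizers of $\fo_\pi$. For $j\ge0$ the element $\eu_{j\alpha}$ has valuation $j$. By Proposition \ref{abel}, $u_\alpha^j$ and $(u_\alpha^*)^j$ therefore generate the components $j\alpha$ and $-j\alpha$ of $\bar A_\pi$. Likewise $v_\beta$ generates the component $\beta$.

Since $\pi(\beta-\alpha)=(\alpha+\beta,\beta-\alpha)=0$, the component $\beta-\alpha$ contains a unit. Multiplication by this unit maps the component $\alpha$ isomorphically onto the component $\beta$. Hence $v_\beta/u_\alpha$ is a unit of $\bar A_\pi$. It follows that
\[
\phi_{\beta\alpha}=\frac{v_\beta}{u_\alpha}\cdot\frac{u_\alpha^*u_\alpha}{\pi},\qquad
\phi^*_{\alpha\beta}=\frac{u_\alpha}{v_\beta}\cdot\frac{v_\beta^*v_\beta}{\pi}
\]
lie in $\bar A_\pi$, and that their product is a unit of $\fo_\pi$. In types O and C the same applies to $(-\alpha,-\beta)$. Thus $\bar A'_\pi\subset\bar A_\pi$.

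Conversely, $X_\bullet$ has a basis consisting of $\alpha$, $\beta-\alpha$, and weights of $E\oplus E'$ orthogonal to $\alpha$ and $\beta$. For each basis vector other than $\alpha$, the algebra $\bar A'_\pi$ contains a unit in the corresponding component, namely $\phi_{\beta\alpha}$ or a component of $u$ or $v$. It also contains the components $j\alpha$ of $\bar A_\pi$ for all $j\in\mathbb Z$. So it is all of $\bar A_\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alg}]
Since $A$ is free over $R$, it is the intersection of its localizations at height one primes. So $A'\subset A$ by Proposition \ref{codim}. In particular $\cO(S)^{G^\vee}=R$. Also $A$ is an $H^\vee$-equivariant $\cO(H^\vee)$-module, so $A=\cO(H^\vee)\otimes A^{H^\vee}$. It remains to show that every $b\in A^{H^\vee}$ lies in $\cO(S)$.

By Proposition \ref{codim}, the ideal $J=\{r\in R:rb\in\cO(S)\}$ is not contained in any prime of height one. The ring $\cO(S)$ is a polynomial ring. If $b\notin\cO(S)$, let $q$ be a prime factor of the denominator of $b$. Then $q$ divides every element of $J$. As $G^\vee$ is connected, $q$ is a semi-invariant. If $q$ is invariant, then $J\subset qR$, which is impossible.

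So $q$ has a nontrivial character, and $G^\vee$ is $\GL_n$ or $\SO_2$. In both cases $S$ has an involution $\sigma$ which fixes $R$ and inverts the characters of semi-invariants. For $\GL_n$ it is $(x,u,u^*,s_0)\mapsto({}^tx,{}^tu^*,{}^tu,s_0)$. For $\SO_2$ it exchanges the two components of $u$. These maps fix $R$ by \eqref{schur}. The primes $q$ and $\sigma q$ have different characters, so they are not associates. Hence the invariant $q\cdot\sigma q$ divides every element of $J$, which is again impossible.
\end{proof}

\section{Formality}\label{formality}
\subsection{Frobenius weights}\label{weights}
We use Deligne's principle that purity implies formality, in the monoidal form of \cite{CH}.

\begin{lem}\label{formal}
Let $\mathcal C$ be a monoidal category and $\mathcal M$ a $\mathcal C$-module, both small, stable, idempotent complete and $\Lambda$-linear. Let $\Fr$ be an automorphism of the pair. Let $\cP$ and $\cQ$ be classes of $\Fr$-equivariant objects which generate $\mathcal C$ and $\mathcal M$, with $1\in\cP$, $\cP*\cP\subset\cP$ and $\cP*\cQ\subset\cQ$. Suppose that every $\Ext^i$ between two objects of the same class is finite-dimensional and pure of weight $i$.

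Let $H\cP$ and $H\cQ$ be the dg categories with these objects, with morphisms $\Ext^\bullet$ and with zero differential. Then the pair $(\mathcal C,\mathcal M)$ is equivalent to $(\Perf\,H\cP,\Perf\,H\cQ)$, by an equivalence which is the identity on $H\cP$ and $H\cQ$.
\end{lem}

\begin{proof}
Let $\mathcal V$ be the symmetric monoidal $\infty$-category of complexes with an automorphism which is locally finite and pure of weight $i$ on $H^i$, for all $i$. Such complexes can be modelled by complexes $M$ of locally finite $\Lambda[\Fr^{\pm1}]$-modules. Let $M^{(i)}\subset M$ be the sum of the generalized eigenspaces of weight $i$. The maps
\[
M\longleftarrow\bigoplus_i\tau_{\le i}M^{(i)}\longrightarrow\bigoplus_iH^i(M)[-i]
\]
are natural quasi-isomorphisms, compatible with tensor products. So the forgetful functor on $\mathcal V$ is equivalent to $H^\bullet$ as a symmetric monoidal functor.

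The classes $\cP$ and $\cQ$ form a monoidal category and a module over it, enriched in $\mathcal V$. Change of enrichment is functorial and preserves these structures \cite{GH}. The forgetful functor yields the corresponding full subcategories of $\mathcal C$ and $\mathcal M$, while $H^\bullet$ yields $H\cP$ and $H\cQ$. Now pass to perfect modules.
\end{proof}

The equivalence for $\mathcal C$ does not depend on $\mathcal M$, and it is compatible with tensor products of categories. For $\mathcal C=\Sat_K$, let $\cP$ consist of the perverse Weil sheaves which are pure of weight zero. Their Ext groups are pure, by rigidity and pointwise purity. The lemma then gives the lift of the derived Satake equivalence used in Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{heart} for $\ell$-adic sheaves]
For $W,W'\in\Rep(G^\vee)$, Theorem \ref{alg} and \eqref{ext} give
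\begin{equation}\label{extS}
\Ext^\bullet(W*\delta,W'*\delta)=(\Hom(W,W')\otimes\cO(S))^{G^\vee}.
\end{equation}
The coordinates of $S$ have positive degree, so $\Ext^0(W*\delta,W'*\delta)=\Hom_{G^\vee}(W,W')$. By (H2), the objects $W_\lambda*\delta$ with $W_\lambda\in\Irr G^\vee$ are therefore simple, perverse and pairwise non-isomorphic.

If all $|\lambda_i|\le r$, then $W_\lambda*\delta$ lies in $\Weil^{(r)}$ by (H1). By Corollary \ref{count} there are no other simple objects, so these objects generate $\Weil_{G,H}$. If $\kappa\ge1$, then $\cO(S)$ vanishes in degree $1$, and the heart is semisimple. This proves Corollary \ref{heart}.

Apply Lemma \ref{formal} with $\cQ=\cP*\delta$. By rigidity, the purity hypothesis reduces to Proposition \ref{pure}. By \eqref{ext} and Theorem \ref{alg}, the pair $(H\cP,H\cQ)$ is that of free equivariant $B$-modules acting on free equivariant $\cO(X)$-modules. Passing to perfect modules gives Theorem \ref{main}.
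\end{proof}

\subsection{D-modules}\label{dmod}
Now take $k=\Lambda=\mathbb C$ and holonomic D-modules, with $\cL_\psi$ the exponential D-module. The lattice model is then a category of modules over the Weyl algebra of $V_F$, and the Hecke action is that of \cite{BDFRT}; see also \cite{BFT,Me}. There is no Frobenius here. We transfer the theorem through the universal ring object, which does not involve $\cL_\psi$.

Let $\bK=\Sp(V)$, with its metaplectic Satake category, and let $\iota\colon K\to\bK$ be the natural map. In either sheaf theory, the inner endomorphisms of $\delta$ form algebras $\cA_K\in\Ind\Sat_K$ and $\cA_\bK\in\Ind\Sat_\bK$. The action of $K_F$ is restricted from that of $\bK_F$, so
\[
\cA_K=\iota^!\cA_\bK
\]
as algebras; see \cite{BDFRT}. Since $\Sat_K$ is rigid, the $\Sat_K$-submodule generated by $\delta$ is the category of compact right $\cA_K$-modules.

Fix $\mathbb C\cong\overline{\mathbb Q}_\ell$. The lax monoidal functor $\iota^!\colon\Ind\Sat_\bK\to\Ind\Sat_K$ is the same in the two theories. Indeed, the Riemann--Hilbert correspondence and the comparison theorem first pass to $\ell$-adic sheaves over $\mathbb C$. One then specializes over the Witt vectors of $\overline{\mathbb F}_p$, as in \cite[\S6.1]{BBD} and \cite{BF}. Over that ring, take the category generated by the extensions by zero of the twisted constant sheaves on the orbits. These are universally locally acyclic, because Bott--Samelson varieties have relative normal crossing boundary and the twisting is tame. So restriction to either geometric fibre is an equivalence. Convolution, duality and $\iota^*$ preserve these categories, on each finite union of orbits, and commute with restriction.

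\begin{lem}\label{universal}
Under this identification, the algebras $\cA_\bK$ of the two theories are isomorphic.
\end{lem}

\begin{proof}
Let $\Sigma$ be the Kostant slice of $\bK^\vee$, and put $X_0=\bK^\vee\times\Sigma$. Let $B_0$ be the algebra $B$ for $\bK$. Under derived Satake, both algebras become equivariant dg $B_0$-algebras with cohomology $\cO(X_0)$. For D-modules this is the computation of the universal ring object in \cite[\S1.8]{BDFRT}. For $\ell$-adic sheaves it is Theorem \ref{alg} for row 4 with $n=0$.

The obstructions to the formality of such an algebra lie in the Hochschild cohomology groups
\[
HH^j\big(\cO(X_0)/B_0\big)^{\bK^\vee},\qquad j\ge3,
\]
in internal degree $2-j$. The map $X_0\to\Spec B_0$ is smooth. So these groups are the invariant sections of the $j$-th exterior power of its relative tangent bundle. Invariant vertical vector fields form a free $\cO(\Sigma)$-module, on the fields $g\mapsto y^{2i-1}g$ of degrees $4i-2>0$. The obstruction groups therefore vanish, and both algebras are formal.
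\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{heart} for D-modules]
By Lemma \ref{universal}, the algebras $\cA_K$ of the two theories are isomorphic. Hence so are the $\Sat_K$-modules generated by $\delta$, and in particular \eqref{extS} holds for D-modules.

It remains to see that $\delta$ generates. Section \ref{irred} applies without change. For irreducible $W$, the D-module $\IC_W\otimes\Theta$ is locally the Fourier transform of a simple one, so it is semisimple. Then (H2) follows from the decomposition and hard Lefschetz theorems for projective direct images of semisimple holonomic D-modules \cite{Mo}. The counting argument of Section \ref{weights} completes the proof.
\end{proof}

\end{document}
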